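# Local potentials in games: the online Johansson–Molloy theorem and a superpolynomial bound for Beck's neighborhood problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that triangle-free graphs of maximum degree Δ have paint number (online list chromatic number) at most (1+o(1))Δ/ln Δ. This settles the order of magnitude of the extremal value. The same method shows that Breaker wins the Maker–Breaker game on every n-uniform hypergraph of maximum degree at most exp(√n/4), for large n. The previous guarantee was for maximum degree n/2. We also improve Breaker's guarantee in the degree game from (1/3−o(1))d to (2/5−o(1))d.

## 1. Results

All graphs and hypergraphs are finite, and graphs are simple.

### 1.1 Online list coloring

In the painting game of Schauz [16] and Zhu [19], each vertex starts with k tokens. In each round Lister marks a nonempty set of uncolored vertices, each of which loses a token. Painter then colors an independent subset of the marked set. Lister wins if a round ends with an uncolored vertex that has no tokens. The *paint number* χ_P(G) is the least k for which Painter can always color all of G. It is at least the list chromatic number.

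Johansson [12] proved that triangle-free graphs of maximum degree Δ have list chromatic number O(Δ/ln Δ). Molloy [15] sharpened this to (1+o(1))Δ/ln Δ. For the paint number, the best bounds I know in terms of Δ are due to Bradshaw and Zeng [4]:

- Δ − (1/4+o(1)) ln Δ for triangle-free graphs;
- (1 − 1/(4r+1))Δ + 2 for r-colorable graphs.

**Theorem 1.** Let G have maximum degree at most Δ.

(a) If G is triangle-free, then χ_P(G) ≤ (1+o(1))Δ/ln Δ as Δ → ∞.

(b) If every neighborhood in G induces an r-colorable graph, and Δ exceeds an absolute constant, then χ_P(G) ≤ 33 ln(8r)·Δ/ln Δ.

Some triangle-free graphs have chromatic number at least (1/2−o(1))Δ/ln Δ [3]. Thus (a) is sharp up to a factor 2+o(1), and **the largest paint number of a triangle-free graph of maximum degree Δ is Θ(Δ/ln Δ).**

### 1.2 Beck's neighborhood problem

Maker and Breaker alternately claim vertices of a hypergraph, with Maker moving first. Maker wins if he claims all vertices of some edge. Let f(n) be the least maximum degree of an n-uniform hypergraph on which Maker wins. Beck's Neighborhood Conjecture, in its weakest form, says that f(n) grows exponentially [2, Open Problem 9.1].

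Gebauer, Szabó and Tardos [8] showed that f(n) ≤ (1+o(1))2ⁿ/(en). The best known lower bound has been f(n) > n/2, from the 1963 pairing argument of Hales and Jewett [10]; see Knox [13]. Chen, Chen and Yang [5] recently proved, in dual language, that for fixed maximum degree Δ and large n, Breaker can claim n/(Δ+1) − o(n) vertices of every edge.

**Theorem 2.** Consider an n-uniform hypergraph with n ≥ 2 and maximum degree Δ ≥ 1.

(a) If n ≥ 14 ln²(nΔ), then Breaker wins. In particular, **f(n) > exp(√n/4) for all large n.**

(b) If n ≥ 100 ln²(nΔ), then Breaker can claim at least n/(12 ln(100Δ)) vertices of every edge.

### 1.3 The degree game

Here the players claim edges of a graph of minimum degree d, and Breaker wants many edges at every vertex. Improving the pairing bound ⌊d/4⌋ was a long-standing problem [2, Open Problem 16.1], [14]. Chen, Chen and Yang [5] obtained d/3 − √(d ln d) for large d.

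**Theorem 3.** On every graph of minimum degree d, Breaker can claim at least 2d/5 − O(√(d ln d)) edges at every vertex.

Theorem 2 does not prove the exponential Neighborhood Conjecture, and Theorem 3 does not decide whether (1/2−o(1))d is attainable. All our strategies are deterministic, but we make no claim about their efficiency.

### 1.4 Method and credit

The starting point is the potential method of Gutowski, Krawczyk, Maziarz, West, Zając and Zhu [9] for the slow-coloring game. They assign local potentials, construct several candidate replies, and check locally that the average reply is good enough. Some reply must then be good globally.

Slow coloring scores the *sum* over the vertices of the number of times each is marked, so that last step is linearity. The painting game scores the *maximum*. We keep the local averaging and replace linearity by Lemma 5, which preserves Shearer's local lemma condition [18] from round to round.

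Maintaining Shearer's condition during a game is due to Chen, Chen and Yang [5]. They proved essentially the case of Lemma 5 in which only the coordinates in one clique change. Harvey, Srivastava and Vondrák [11] used a related rounding argument. Theorem 1 needs the general lemma, because one round can affect the whole graph. Theorems 2 and 3 need only the clique case, and what is new in them is the choice of replies and potentials.

Section 3 draws on the local analysis of the hard-core model (see [6]) and on a counting argument of Alon [1]. The exponential weights in Section 4 follow Erdős and Selfridge [7].

## 2. The averaging lemma

Let Γ be a graph on a finite set U, with closed neighborhoods N[i]. For p ∈ [0,∞)^U and S ⊆ U, put

$$Z_S(p)=\sum_{I\subseteq S,\ I\text{ independent}}(-1)^{|I|}\prod_{i\in I}p_i .$$

For i ∈ S we have

$$Z_S(p)=Z_{S-i}(p)-p_i\,Z_{S\setminus N[i]}(p). \tag{1}$$

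Call p *safe on S* if Z_T(p) > 0 for all T ⊆ S, and *safe* if it is safe on U. Taking T = {i} shows that **every coordinate of a safe vector is less than 1.**

The first lemma is standard.

**Lemma 4.** If D ≥ 2 and |N[i]| ≤ D for all i, then the constant vector 1/(eD) is safe.

*Proof.* We show by induction on |S| that $Z_S\ge(1-1/D)Z_{S-i}>0$ for all i ∈ S. Delete the neighbors of i from S−i one at a time. The induction hypothesis gives

$$Z_{S\setminus N[i]}\le(1-1/D)^{-(D-1)}Z_{S-i}\le e\,Z_{S-i}.$$

Now apply (1). ∎

**Lemma 5.** Let p be safe. Let X be a random vector in [0,∞)^U, on a finite probability space, such that

$$\mathbb E\big[X_i\mid (X_j)_{j\notin N[i]}\big]\le p_i\qquad\text{for every }i\in U.$$

Then X is safe with positive probability.

*Proof.* We first prove a claim, using a continuity argument of the kind in Scott and Sokal [17].

*Claim.* If i ∈ S, q is safe on S−i, and Z_S(q) > 0, then q is safe on S.

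For t ∈ [0,1], let q(t) be q with q_i replaced by tq_i. Then q(0) is safe on S. The function Z_S(q(t)) is affine in t and positive at both ends, so it is positive throughout.

If q is not safe on S, take the least t at which Z_T(q(t)) = 0 for some T ⊆ S. At this t we have Z_R(q(t)) ≥ 0 for all R ⊆ S. By (1), enlarging T to S one element at a time cannot increase the value of Z. Hence Z_S(q(t)) ≤ 0, a contradiction. This proves the claim.

Define $Z_S^+(q)$ to be Z_S(q) if q is safe on S, and 0 otherwise. For i ∈ S,

$$Z^+_S(q)\ge Z^+_{S-i}(q)-q_i\,Z^+_{S\setminus N[i]}(q). \tag{2}$$

Indeed, if q is not safe on S−i, the right side is at most 0. Otherwise the right side equals Z_S(q). That is either at most 0 or, by the claim, equal to the left side.

Put $B_S=\mathbb E\,Z_S^+(X)$. The variable $Z^+_{S\setminus N[i]}(X)$ is a nonnegative function of the coordinates outside N[i]. So (2) and the hypothesis give

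$$B_S\ge B_{S-i}-p_iB_{S\setminus N[i]}.$$

Let ρ_S = B_S/Z_S(p). We show by induction on |S| that $\rho_S\ge\rho_{S-i}$ for all i ∈ S. The induction hypothesis gives $\rho_{S\setminus N[i]}\le\rho_{S-i}$. Therefore

$$B_S\ge\rho_{S-i}\big(Z_{S-i}(p)-p_iZ_{S\setminus N[i]}(p)\big)=\rho_{S-i}Z_S(p).$$

Thus ρ_U ≥ ρ_∅ = 1, so B_U > 0. ∎

**The clique case.** The hypothesis of Lemma 5 holds if X_i = p_i outside some clique of Γ and 𝔼X_i ≤ p_i inside it.

In each application we attach a vector of potentials to the position, and this vector is initially safe. After each move of the opponent we describe a random reply whose new potentials satisfy Lemma 5. Our player then *chooses* an outcome for which the vector remains safe.

## 3. Proof of Theorem 1

For a graph F, let $P_F(\lambda)=\sum_I\lambda^{|I|}$, where the sum is over the independent sets of F.

**Proposition 6.** Let G have maximum degree at most Δ, where Δ ≥ 1. Let λ > 0, 0 < z < 1 and τ > 1. Suppose that

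$$\frac{\lambda+P_F(\lambda)}{P_F(z\lambda)}\ge\tau \tag{3}$$

for every induced subgraph F, possibly with no vertices, of every open neighborhood in G. Then χ_P(G) ≤ ⌈T⌉, where

$$T=\frac{\Delta\ln(1/z)+1+\ln(\Delta^2+1)}{\ln\tau}.$$

*Proof.* Let Γ join vertices at distance at most 2 in G, and put D = Δ²+1. Let t(v) be the number of times v has been marked, and c(v) its number of colored neighbors. Define

$$p_v=\begin{cases}\tau^{t(v)}z^{c(v)}/(eD)&\text{if }v\text{ is uncolored},\\0&\text{otherwise.}\end{cases}$$

Initially p is safe, by Lemma 4.

Suppose p is safe and Lister marks M. Choose an independent set I ⊆ M with probability proportional to $\lambda^{|I|}$. Let X be the potential vector after I is colored.

Each X_u is determined by I ∩ N_G[u]. If u has distance at least 3 from v, then X_u is determined by J = I ∖ N_G[v]. So it suffices to prove 𝔼[X_v | J] ≤ p_v.

If v ∉ M, then X_v ≤ p_v in every outcome. Suppose v ∈ M, and let F be the graph induced by the marked neighbors of v that have no neighbor in J. Given J, the set I ∩ N_G[v] has one of two forms:

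- It is {v}. This has weight λ and gives X_v = 0.
- It is an independent set K of F. This has weight $\lambda^{|K|}$ and gives $X_v=p_v\tau z^{|K|}$.

By (3),

$$\mathbb E[X_v\mid J]=p_v\,\tau\,\frac{P_F(z\lambda)}{\lambda+P_F(\lambda)}\le p_v .$$

By Lemma 5, Painter can keep p safe. At the end of every round, each uncolored vertex then satisfies $\tau^{t(v)}z^{\Delta}<eD$. This says that t(v) < T, so ⌈T⌉ tokens suffice. ∎

For both parts of Theorem 1, put

$$\ell=\ln\Delta,\qquad \eta=\ell^2/\Delta,\qquad z=1-\eta.$$

The numerator of T is then (1+o(1))ηΔ.

**Proof of (a).** Take λ = 1/ℓ. Each F is edgeless, say with k vertices, so P_F(λ) = (1+λ)^k.

If λk ≤ ℓ − 5 ln ℓ, the ratio in (3) is at least

$$1+\lambda e^{-\lambda k}\ge1+\ell^4/\Delta=1+\eta\ell^2 .$$

Otherwise it is at least

$$\Big(1-\frac{\eta\lambda}{1+\lambda}\Big)^{-k}\ge\exp\Big(\frac{\eta(\ell-5\ln\ell)}{1+\lambda}\Big).$$

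Since ηℓ² → 0, condition (3) holds with ln τ = (1−o(1))ηℓ. Hence T = (1+o(1))Δ/ℓ. ∎

**Proof of (b).** Take λ = 1, δ = 1/(8 ln(8r)) and s = δℓ/2. If P_F(1) ≤ √Δ, the ratio in (3) is at least 1 + 1/√Δ.

Otherwise write P_F(1) = 2^x, so that x ≥ ℓ/2. Since F is r-colorable, it has an independent set of size at least |V(F)|/r. Hence |V(F)| ≤ rx. The number of subsets of V(F) of size at most δx is therefore at most

$$(8r)^{\delta x}\Big(1+\frac1{8r}\Big)^{rx}\le e^{x/4}\le 2^{x-1}$$

for large Δ. So at least half of the independent sets of F have size at least s. The ratio in (3) is then at least 2/(1+z^s), and

$$\ln\frac2{1+z^s}\ge\frac{1-e^{-\eta s}}2=\Big(\frac12-o(1)\Big)\eta s.$$

Since ηs = o(1/√Δ), condition (3) holds in both cases with ln τ = (1/2−o(1))ηs, uniformly in r. This gives T ≤ (32+o(1)) ln(8r)·Δ/ℓ. ∎

## 4. Proof of Theorem 2

### A convention

In this section and the next, an element of the board is *free* if Maker has not claimed it and Breaker has not *named* it. After each move of Maker, Breaker names at most one free element.

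He claims the named element if he does not already own it. If he already owns it, or names nothing, he makes an arbitrary legal move if there is one. Thus every named element belongs to Breaker, and every element is free just before Maker claims it.

### Parameters

Either hypothesis of the theorem implies n ≥ 14 ln² n, and hence n ≥ 500. Put

$$L=\ln(n\Delta),\qquad \ell=\ln(100\Delta),\qquad \varepsilon=e^{2\ell/n}-1 .$$

Then L ≥ 6, ℓ ≤ L, and 2ℓ/n ≤ 1/(7L) ≤ 1/42. Consequently

$$\varepsilon n\le2.04\,\ell. \tag{4}$$

### The random reply

Each edge A has a *weight* w_A, initially 1/(100Δ). The *heat* of a vertex y is

$$h(y)=\sum_{A\ni y}w_A.$$

Its initial value h₀(y) is at most 1/100. Each vertex also has a *mass* m(y), initially 0.

Suppose Maker claims x. Call the move *hot* if h(x) > 1 at that moment, and *cold* otherwise.

After a hot move, Breaker names nothing, and no weight or mass changes.

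After a cold move, define

$$\mu(y)=\frac1n\sum_{A\supseteq\{x,y\}}w_A$$

for each vertex y that is still free, and μ(y) = 0 for all other y. Every edge has n vertices, so $\sum_y\mu(y)\le h(x)\le1$. Then:

1. Name y with probability μ(y), and name nothing with the remaining probability.
2. Add μ(y) to m(y) for every y.
3. Multiply w_A by 1+ε for every edge A containing x.

Steps 2 and 3 do not depend on the outcome of step 1. Write m(A) and μ(A) for sums over the vertices of A.

The point is that an edge can contain only a limited number of cold moves, while a vertex can become hot only by accumulating mass.

**Lemma 7.** Whatever the outcomes of step 1, an edge A in which Maker owns a vertices satisfies

$$m(A)\ge\frac{0.48}{\ell}\Big(a-\frac n2-1\Big).$$

*Proof.* Suppose the k-th cold move in A is at x. Just before that move,

$$e^{-\ell}(1+\varepsilon)^{k-1}=w_A\le h(x)\le1.$$

So k ≤ n/2 + 1. Hence at least a − n/2 − 1 of Maker's moves in A were hot.

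A cold move raises the heat of each remaining free vertex y by exactly εnμ(y). So, as long as y is free,

$$h(y)=h_0(y)+\varepsilon n\,m(y).$$

By (4), a vertex claimed in a hot move has mass greater than 0.99/(εn) ≥ 0.48/ℓ. Summing over these vertices proves the lemma. ∎

### From mass to claimed vertices

Let b(A) be the number of named vertices of A. We use the convention 0⁰ = 1.

**Lemma 8.** Fix θ ∈ [0,1). Breaker can choose the outcomes of step 1 so that, throughout the game, every edge A satisfies

$$\theta^{\,b(A)}\,e^{(1-\theta)m(A)}<e^{3L+1}.$$

*Proof.* Let Γ join two edges if their distance in the intersection graph of the hypergraph is at most 3. Each edge meets at most nΔ edges, including itself. So closed neighborhoods in Γ have size at most $D=(n\Delta)^3=e^{3L}$. Put

$$p_A=\frac{\theta^{\,b(A)}e^{(1-\theta)m(A)}}{eD}.$$

This vector is initially safe by Lemma 4, and hot moves do not change it.

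After a cold move at x, the random reply lies in A with probability μ(A). The new potential X_A therefore satisfies

$$\mathbb E X_A=p_A\big(1-(1-\theta)\mu(A)\big)e^{(1-\theta)\mu(A)}\le p_A .$$

Moreover, X_A = p_A unless A meets an edge containing x. The edges that meet an edge containing x form a clique of Γ. By the clique case of Lemma 5, Breaker can keep p safe. In particular p_A < 1 for every A. ∎

**Proof of (a).** Use θ = 0. Suppose Maker claims all of A. Then b(A) = 0, so Lemma 8 gives m(A) < 3L+1. But Lemma 7, with n ≥ 500, n ≥ 14L² and L ≥ 6, gives

$$m(A)\ge0.239\,\frac nL\ge3.3L>3L+1.$$

This is a contradiction.

Finally, if Δ ≤ exp(√n/4), then 14 ln²(nΔ) ≤ (7/8+o(1))n. So the hypothesis holds for large n. ∎

**Proof of (b).** Use θ = 1/2, and consider an edge A at the end of the game. If Maker owns at most 0.9n of its vertices, there is nothing to prove.

Otherwise Lemma 7 gives m(A) ≥ 0.19n/ℓ. Since n ≥ 100L², we have 3L+1 ≤ 3.2L ≤ 0.032n/ℓ. By Lemma 8,

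$$b(A)\ln2>\frac{m(A)}2-(3L+1)\ge0.063\,\frac n\ell.$$

Hence b(A) > n/(12ℓ). ∎

## 5. Proof of Theorem 3

At each vertex, keep exactly d edge-ends and move every other edge-end to a new leaf. It then suffices to prove the following for large d:

> On a graph G of maximum degree at most d, Breaker can keep Maker's degree at every vertex at most 3d/5 + O(√(d ln d)).

The bound d/3 corresponds to Szabó's heuristic of replying at a uniformly random endpoint of Maker's edge (see [5]). A reply at u also helps a neighbor of u. We account for this help, and use it to bias later replies towards u.

### An elementary inequality

For α ≥ 1, let

$$V(\alpha)=\frac8{15}+\frac3{20}\max\Big\{\frac53-\alpha,\,0\Big\}^2 .$$

For α, β ∈ [1, 5/3], let

$$W(\alpha)=V(\alpha)-\alpha V'(\alpha)=\frac{19-3\alpha^2}{20},\qquad s(\alpha,\beta)=\frac12+\frac34(\alpha-\beta).$$

Then V(1) = 3/5, 0 < W < 1, 0 ≤ s ≤ 1, and s(α,β) + s(β,α) = 1. We claim that

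$$\beta V(\alpha)+s(\alpha,\beta)W(\alpha)\ge1. \tag{5}$$

The left side is affine in β. Write α = 1+t with 0 ≤ t ≤ 2/3. Its values at β = 1 and β = 5/3 are, respectively,

$$1+\frac t4-\frac{3t^2}{20}-\frac{9t^3}{80}\qquad\text{and}\qquad 1+\frac{4t}{15}+\frac{t^2}{40}-\frac{9t^3}{80}.$$

Both are at least 1 on this interval, which proves (5).

Also, V′ is (3/10)-Lipschitz, and 0 ≤ −αV′(α) ≤ 1/5. So for α ∈ [1, 5/3] and k ≥ 1,

$$V(\alpha+\alpha/k)\le V(\alpha)+\frac{\alpha V'(\alpha)}k+\frac5{12k^2},$$

and hence

$$\Big(1-\frac1k\Big)V(\alpha+\alpha/k)\le V(\alpha)-\frac{W(\alpha)}k+\frac1{k^2}. \tag{6}$$

### The random reply

Each vertex v has a parameter α_v ∈ [1, 5/3], initially 1. After Maker claims uv, select u with probability s(α_u, α_v), and select v otherwise.

Suppose the selected vertex now has k free edges. If k = 0, do nothing. Otherwise name one of these edges uniformly at random, and replace the parameter α of the selected vertex by min{5/3, α+α/k}.

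Let a_w be Maker's degree at w, and k_w the number of free edges at w. Put

$$S_w=\sum_{y:\ wy\text{ free}}\alpha_y,\qquad Y_w=a_w+V(\alpha_w)S_w+4\sum_{j=1}^{k_w}\frac1j .$$

Then a_w ≤ Y_w, and the initial value $Y_w^0$ is at most 3d/5 + O(ln d).

Fix a position and a move uv of Maker. Let δ_w be the change in Y_w over this move and the random reply. Let N_w ∈ {0,1,2} be the decrease in k_w.

**Lemma 9.** There is an absolute constant C such that every vertex w satisfies

$$\mathbb E\delta_w\le0,\qquad|\delta_w|\le C,\qquad\mathbb E\delta_w^2\le C\,\mathbb EN_w.$$

*Proof.* First take w = u; the case w = v is symmetric. Let k and S be the values of k_u and S_u after Maker's move, so that k ≤ S ≤ 2k. Maker's move changes Y_u by

$$1-\alpha_vV(\alpha_u)-\frac4{k+1}.$$

If v is selected, Y_u does not change further, because uv is no longer free.

If u is selected and k ≥ 1, the new value of S_u has expectation S(1−1/k). Since V is constant beyond 5/3, inequality (6) bounds the expected further change in Y_u by

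$$-\frac{W(\alpha_u)S}k+\frac S{k^2}\le-W(\alpha_u)+\frac4{k+1}.$$

The right side is also a valid bound when k = 0, since then there is no further change. Hence, by (5),

$$\mathbb E\delta_u\le1-\alpha_vV(\alpha_u)-s(\alpha_u,\alpha_v)W(\alpha_u)\le0 .$$

Any update changes α_u by O(1/k), while S ≤ 2k. So δ_u = O(1). The second-moment bound follows because N_u ≥ 1.

Now take w ∉ {u,v}, and condition on the selected endpoint, say u. If uw is not free, then δ_w = N_w = 0. Otherwise let k be the number of free edges at u. There are two possibilities:

- With probability 1/k, the edge uw is named. The term α_u disappears from S_w, N_w = 1, and δ_w = O(1).
- Otherwise that term grows by a factor of at most 1+1/k, N_w = 0, and δ_w = O(1/k).

Since (1−1/k)(1+1/k) ≤ 1, and the harmonic sum cannot increase, we have 𝔼δ_w ≤ 0. Also 𝔼δ_w² = O(1/k) = O(𝔼N_w). ∎

### Choosing the outcomes

Let Γ join vertices at distance at most 3 in G. Put D = (d+1)³, θ = √((ln d)/d), and

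$$p_w=\frac1{eD}\exp\Big(\theta\,(Y_w-Y_w^0)-4C\theta^2\big(\deg_G(w)-k_w\big)\Big).$$

Initially p is safe. A round multiplies p_w by $e^\xi$, where ξ = θδ_w − 4Cθ²N_w. For large d we have |ξ| ≤ 1, so $e^\xi\le1+\xi+\xi^2$. Lemma 9 and N_w² ≤ 2N_w give

$$\mathbb Ee^\xi\le1+\big(-4C\theta^2+2C\theta^2+64C^2\theta^4\big)\mathbb EN_w\le1 .$$

Only coordinates in N_G[u] ∪ N_G[v] change, and this set is a clique of Γ. By Lemma 5, Breaker can keep p safe. Then p_w < 1 throughout the game, so

$$a_w\le Y_w\le Y_w^0+4C\theta d+\frac{\ln(eD)}\theta\le\frac{3d}5+O\big(\sqrt{d\ln d}\big).\qquad∎$$
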